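\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\uf}{\underline{f}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\title{Local limit theorem and local large deviations for periodic Lorentz gases with small scatterers in every dimension}
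\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the collision map of the periodic Lorentz gas with small spherical scatterers in any dimension $d\ge2$, we prove a mixing local limit theorem and local large deviations, at the resolution of a single scatterer and with estimates that are uniform in the radius. It follows that the gas is transient when $d\ge3$. When $d=3$, we find the asymptotics of its Green function.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The central limit theorem locates a random walk only up to the diffusive scale. Whether the walk returns, and how often it visits a distant site, is decided by two finer results. The local limit theorem evaluates the probability of a given site at typical distances, and local large deviations (LLD) bound it further out. For increments with infinite variance, LLD were developed by Caravenna \& Doney~\cite{CD19} and Berger~\cite{Berger} in order to prove strong renewal theorems.

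A deterministic counterpart of such a walk is the periodic Lorentz gas with infinite horizon. For a fixed planar table, its local theory is well developed. Sz\'asz \& Varj\'u~\cite{SV07} proved the central limit theorem with the normalisation $\sqrt{n\log n}$ predicted by Bleher~\cite{Bleher}, together with the local limit theorem and recurrence; see also~\cite{ChD09}. P\`ene~\cite{Pene19} proved mixing for the infinite measure preserving collision map. Melbourne, P\`ene \& Terhesiu~\cite{MPT}, whose paper is our starting point, proved LLD, and this led to mixing for the flow~\cite{PT23}.

Two basic questions lie outside this theory. The first is what happens in space. For $d\ge3$, the exponential mixing theorem of B\'alint \& T\'oth~\cite{BT08} requires finite horizon and an unverified hypothesis on the complexity of the singularities. With infinite horizon, the tail of a single flight was found by Dettmann~\cite{Det12} and N\'andori, Sz\'asz \& Varj\'u~\cite{NSV}. We know of no local limit theorem in this setting, nor of a proof that the particle escapes to infinity as P\'olya's theorem suggests. The second question is what happens when the radius $\rho$ of the scatterers shrinks. Building on the Boltzmann--Grad limit of Marklof \& Str\"ombergsson~\cite{MS11}, Marklof \& T\'oth~\cite{MT16} proved a central limit theorem when first $\rho\to0$ and then $n\to\infty$, and asked about the joint limit. For $d=2$, B\'alint, Bruin \& Terhesiu~\cite{BBT} obtained central and local limit theorems when $\rho\to0$ slowly enough, at a pace that depends on an unspecified rate of mixing. We address both questions at the local level.

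Fix $d\ge2$ and a lattice $\cL\subset\R^d$ of covolume one, and centre a reflecting ball of radius $\rho$ at each lattice point. Let $T:M\to M$ be the collision map modulo $\cL$ and let $\mu$ be its Liouville probability measure. In the coordinates of Section~\ref{sec:setup}, $(M,\mu)$ does not depend on $\rho$. Let $\kappa:M\to\cL$ be the vector from the centre of the current scatterer to the centre of the next one, and let $\kappa_n=\sum_{j=0}^{n-1}\kappa\circ T^j$. Set
\[
\Lambda=\rho^{1-d},\qquad a_n=\Lambda\sqrt{n\log n}.
\]
The mean free path is of order $\Lambda$. Let $\cP$ contain one vector from each pair $\pm k$ of primitive vectors of the dual lattice $\cL^*$. Writing $\Sp$ for the unit sphere and $\hat k=k/|k|$, define
\[
\Sigma_\rho=\frac1{\Lambda|\Sp|}\sum_{k\in\cP}\frac{(1-2\rho|k|)_+^2}{|k|}\,(I-\hat k\otimes\hat k).
\]
Primitive vectors have density $1/\zeta(d)$, so this is a Riemann sum and
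\begin{equation}\label{eq:Sigma}
\lim_{\rho\to0}\Sigma_\rho=\frac{2^{1-d}}{d^2(d+1)\zeta(d)}\,I,
\end{equation}
which is the covariance found in~\cite{MT16}. Let $g_\rho$ be the density of the centred normal distribution with covariance $\Sigma_\rho$. In our main results, $\rho_0$, $\eps_0$ and $c$ are positive constants depending only on $\cL$.

\begin{thm}[Local limit theorem]\label{thm:llt}
The following hold as $n\to\infty$.
\begin{itemize}
\item[(a)] For all continuous $F,G:\overline M\to\R$,
\[
a_n^d\int_{\{\kappa_n=N\}}F\;G\circ T^n\,d\mu-g_\rho(N/a_n)\int F\,d\mu\int G\,d\mu\to0
\]
uniformly in $N\in\cL$ and $\rho\in[e^{-\eps_0n},\rho_0]$.
\item[(b)] $\sum_{N\in\cL}\big|\mu(\kappa_n=N)-a_n^{-d}g_\rho(N/a_n)\big|\to0$ uniformly in $\rho\in(0,\rho_0]$.
\end{itemize}
\end{thm}

\begin{thm}[LLD]\label{thm:lld}
For each $q\ge2$ there exists $C_q>0$ such that
\[
\mu(\kappa_n=N)\le C_q\Big(\frac1{a_n^d}+e^{-cn}\Big)\Big(\frac{n\Lambda^2}{|N|^2}+\frac{a_n^q}{|N|^q}\Big)
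\]
for all $\rho\in(0,\rho_0]$, $n\ge2$ and $N\in\cL\setminus\{0\}$.
\end{thm}

\begin{cor}[Transience and the Green function]\label{cor:polya}
Fix $\rho\in(0,\rho_0]$. If $d\ge3$, then $|\kappa_n|\to\infty$ almost everywhere. If $d=3$, then
\[
\sum_{n\ge0}\mu(\kappa_n=N)\sim
\frac{\rho^4}{4\pi\,(\det\Sigma_\rho)^{1/2}\,(N\cdot\Sigma_\rho^{-1}N)^{1/2}\,\log|N|}
\quad\text{as $|N|\to\infty$.}
\]
\end{cor}

\begin{rmk}
(a) For fixed $\rho$, Theorem~\ref{thm:llt}(a) says in particular that the collision map on $M\times\cL$ is mixing, in the sense of infinite ergodic theory, with rate $(n\log n)^{-d/2}$.
\\[.75ex]
(b) For Gibbs--Markov maps, the LLD bound is $na_n^{-d}|N|^{-2}\log|N|$, see~\cite{MeT}. In~\cite{MPT}, this bound is proved for planar Lorentz gases with an extra factor $\log\log|N|$. For fixed $\rho$ and $|N|\ge a_n$, Theorem~\ref{thm:lld} gives it in every dimension, with $\log n$ in place of $\log|N|$. Taking $q$ large removes the logarithm once $|N|\ge a_n(\log n)^\eps$.
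\\[.75ex]
(c) Theorem~\ref{thm:llt}(b) contains the central limit theorem for the collision map in the joint limit of~\cite{MT16}, with no relation between $n$ and $\rho$. It says considerably more. The distribution of $\kappa_n$ is flat down to the lattice scale, although a single flight covers a distance of order $\rho^{1-d}$ and is subject to arithmetic constraints.
\\[.75ex]
(d) Unlike~\cite{SV07,MPT}, we need the scatterers to be small and spherical. We do not treat the flow, and we do not know whether the restriction $\rho\ge e^{-\eps_0n}$ in Theorem~\ref{thm:llt}(a) can be dropped.
\end{rmk}

The main step is to cut the sequence $\kappa\circ T^j$ into exactly independent blocks. Uniformly in $\rho$, the length of a block has exponential tails and its displacement has a component spread evenly over a ball of radius $c\Lambda$. For this we follow pieces of wave fronts, in the spirit of the standard pairs of Chernov \& Dolgopyat (see~\cite{ChD09,CM}), and arrange that each step consults only a random, usually short, part of the past. This way of producing regeneration comes from the theory of processes with long memory~\cite{Lalley,CFF}. When $d\ge3$, a nearly grazing collision hardly expands some directions, however small $\rho$ may be. Such collisions are controlled by a lattice point count, which takes the place of a complexity hypothesis.

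Section~\ref{sec:setup} describes the billiard and Section~\ref{sec:flight} treats a single flight. The two key estimates are formulated in Section~\ref{sec:key}, and Section~\ref{sec:pfkey} is devoted to their proof. The main results are deduced in Section~\ref{sec:main}.

\paragraph{Notation}
Constants $C,c>0$, and those implied by $\ll$, $\gg$ and $O(\cdot)$, depend only on $\cL$ unless stated otherwise. In particular they do not depend on $\rho\in(0,\rho_0]$. They may change from line to line, and $\rho_0$ is decreased finitely many times. The open ball of radius $r$ about $x$ is $B_r(x)$, the area of $E\subset\Sp$ is $|E|$, and $P_v$ is the orthogonal projection onto $v^\perp$. A dyadic number is an integer power of $2$.

\section{Set up}
\label{sec:setup}

Let $M=\{(p,v)\in\Sp\times\Sp:p\cdot v>0\}$, where $(p,v)$ stands for a particle leaving the point $\rho p$ with velocity $v$. Put $\gamma=p\cdot v$ and $s=P_vp$, so that $p=s+\gamma v$. Then
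\begin{equation}\label{eq:mu}
d\mu=(\omega|\Sp|)^{-1}\,ds\,dv,
\end{equation}
where $\omega$ is the volume of the unit ball in $\R^{d-1}$. The same formula holds with the incoming velocity in place of $v$.

Write $(p_j,v_j)=T^j(p,v)$, $\gamma_j=p_j\cdot v_j$, $\xi_j=\kappa\circ T^j$ and $X_j=\xi_j/\Lambda$. Let $\tau_j$ be the length of the $j$'th flight. Then $\tau_j\ge c_0$, where $2c_0$ is the length of a shortest nonzero vector of $\cL$, and
\[
\tau_jv_j=\xi_j+\rho(p_{j+1}-p_j),\qquad v_j=v_{j-1}+2\gamma_jp_j.
\]
By time reversal, $(\xi_0,\dots,\xi_{n-1})$ and $(-\xi_{n-1},\dots,-\xi_0)$ have the same distribution.

Unit vectors satisfy $(aw-a'w')\cdot(w-w')=\frac12(a+a')|w-w'|^2$. Hence for two orbits, with $\xi_j=\xi'_j$ in the first identity,
\begin{align}
(p_{j+1}-p'_{j+1})\cdot(v_j-v'_j)&=(p_j-p'_j)\cdot(v_j-v'_j)+\tfrac{\tau_j+\tau'_j}{2\rho}|v_j-v'_j|^2,\label{eq:fl}\\
(p_j-p'_j)\cdot(v_j-v'_j)&=(p_j-p'_j)\cdot(v_{j-1}-v'_{j-1})+(\gamma_j+\gamma'_j)|p_j-p'_j|^2,\label{eq:co}\\
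(p-p')\cdot(v-v')&=(s-s')\cdot(v-v')+\tfrac12(\gamma+\gamma')|v-v'|^2.\label{eq:ps}
\end{align}

We use the following standard facts about wave fronts~\cite{SC87,BT08}. A family of rays normal to a hypersurface remains such a family after reflection. Let $\cB\ge0$ be its curvature operator. The map sending a ray to its direction has Jacobian $\det\cB$ with respect to cross-sectional area. A flight of length $\tau$ multiplies this area by $\det(I+\tau\cB)$ and replaces $\cB$ by $\cB(I+\tau\cB)^{-1}$. A collision preserves the area and, up to an isometry, replaces $\cB$ by $\cB+\Theta$. Here $\Theta$ is symmetric, with one eigenvalue $2/(\rho\gamma)$ and $d-2$ eigenvalues $2\gamma/\rho$.

\begin{prop}\label{prop:cyl}
If $\xi_j=\xi'_j$ for $|j|\le m$, then $|v_0-v'_0|^2+\gamma_0|p_0-p'_0|^2\ll m^{-1/2}$.
\end{prop}

\begin{proof}
Let $I_j=(p_j-p'_j)\cdot(v_j-v'_j)$, so $|I_j|\le2|v_j-v'_j|\le4$. By~\eqref{eq:fl} and~\eqref{eq:co},
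\[
I_{j+1}-I_j\ge|v_j-v'_j|^2+\gamma_{j+1}|p_{j+1}-p'_{j+1}|^2\quad\text{for $|j|\le m$.}
\]
Hence $|v_j-v'_j|^2\le8/m$ for some $j=j_-\in[-m,-1]$ and some $j=j_+\in[1,m]$. The quantity to be estimated is at most $I_{j_+}-I_{j_-}\ll m^{-1/2}$.
\end{proof}

\section{Estimates for a single flight}
\label{sec:flight}

Khinchin's flatness theorem (see~\cite{KL}) states that if the interior of a convex body $\mathcal K$ misses a translate of a lattice, then $\max_{x,y\in\mathcal K}k\cdot(x-y)\le C$ for some nonzero vector $k$ of the dual lattice, where $C$ depends only on the dimension.

Call $k\in\cP$ a \emph{$K$-resonance of $v\in\Sp$ at length $L$} if $|k|\le K/\rho$ and $|k\cdot v|\le K/L$. A segment is \emph{free} if it misses the open scatterers. Applying flatness to its $\rho$-neighbourhood, we find $K_0\ge1$ such that the direction of any free segment of length $L$ has a $K_0$-resonance at length $L$. Let $\cR_A$ be the set of directions having a $K_0$-resonance at length $A\Lambda$.

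We often use that $\sum_{k\in\cP,\,|k|\le R}|k|^{-1}\ll R^{d-1}$. Also, a cylinder of length $L\gg1$ and radius $R\ll L$ contains $O(L(1+R^{d-1}))$ lattice points, and its hyperplane sections have area $O(LR^{d-2})$. The tail bound in the next lemma is of the type proved in~\cite{BGW}.

\begin{lemma}\label{lem:flight}
\begin{itemize}
\item[(a)] $|\cR_A\cap B_\beta(e)|\ll\beta^{d-2}/A$ for all $e\in\Sp$ and $\beta,A>0$. Moreover, $\mu(|X_0|>A)\ll A^{-2}$.
\item[(b)] $|X_j|\ll\gamma_j^{-2d}$ and $|X_j|\ll\gamma_{j+1}^{-2d}$.
\item[(c)] Let $R\ge\rho$. The number of values $\xi$ of $\kappa$ with $L/2<|\xi|\le L$ that lie within distance $R$ of a given line through $0$ is $O(\Lambda LR^{d-2}\min\{1,\rho+L/\Lambda\})$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may suppose that $\beta\le2$. Let $L=A\Lambda$. The cone joining $0$ to the set $\{v\in\Sp\cap B_\beta(e):|k\cdot v|\le K_0/L\}$ lies in a cylinder of radius $\beta$ and in a slab of width $2K_0/(L|k|)$. So this set has area $O(\beta^{d-2}/(L|k|))$. Now sum over $|k|\le K_0/\rho$.

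For fixed $v$, the flights with direction $v$ are disjoint in $\R^d/\cL$, so $\int\tau_0\,ds\le\Lambda$. By Markov's inequality and~\eqref{eq:mu}, $\mu(\tau_0>A\Lambda)\ll|\cR_A|/A\ll A^{-2}$.

(b) We have $1-|s|\ge\gamma^2/2$. If the cylinder $\{tv+y:|t|\le\tau_0,\ y\perp v,\ |y|<\rho\gamma^2/2\}$ contained a nonzero lattice point, it would contain one with $t\ge c_0$, and the scatterer there would block the flight at $\rho s+tv$. By Minkowski's theorem, $\tau_0(\rho\gamma^2)^{d-1}\ll1$. The second bound follows by time reversal.

(c) We may suppose that $R\le L$. The number of all lattice points in the region is
\[
O(L(1+R^{d-1}))=O\big(\Lambda LR^{d-2}(\rho+R/\Lambda)\big),
\]
which suffices if $R\le\Lambda$. Let $R>\Lambda\ge1/\rho$. A resonance $k$ of a flight to $\xi$ satisfies $|k\cdot\xi|\le3K_0$, so for each $k$ only $O(1)$ hyperplanes $k\cdot x\in\Z$ occur. The lattice $\cL\cap k^\perp$ has covolume $|k|$. By Minkowski's second theorem, it has a fundamental domain of diameter $O(|k|)=O(R)$. So each hyperplane contributes $O(LR^{d-2}/|k|)$ points, and we sum over $|k|\le K_0/\rho$.
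\end{proof}

Tail asymptotics for the free path are known for fixed $\rho$~\cite{Det12,NSV} and in the limit $\rho\to0$~\cite{MS11b}. We need them uniformly.

\begin{prop}\label{prop:tail}
For $A\ge1$,
\begin{align*}
\mu(|X_0|>A)&=(\tr\Sigma_\rho)A^{-2}+O(A^{-2-c}),\\
\int_{\{|X_0|\le A\}}X_0\otimes X_0\,d\mu&=2\Sigma_\rho\log A+O(1).
\end{align*}
\end{prop}

\begin{proof}
Since $|X_0-\tau_0v/\Lambda|\le1$, it suffices to show for large $A$ that
\begin{equation}\label{eq:int}
\int v\otimes v\,(\tau_0/\Lambda-A)_+\,d\mu=\Sigma_\rho/A+O(A^{-1-c}).
\end{equation}
Indeed, the trace of the left-hand side is convex in $A$ with derivative $-\mu(\tau_0>A\Lambda)$, so difference quotients with step $A^{1-c/2}$ give the first assertion. Integrating~\eqref{eq:int} in $A$ and using Lemma~\ref{lem:flight}(a) gives the second.

Let $L=A\Lambda$, and let $\phi(v)$ be the volume of the set of $x\in\R^d/\cL$ for which $[x,x+Lv]$ is free. For almost every $v$ we have $\phi(v)=\int(\tau_0/\Lambda-A)_+\,ds$. The points $x$ whose segment keeps distance $\rho$ from all hyperplanes $k\cdot y\in\Z$ have volume
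\[
\phi_k(v)=(1-2\rho|k|-L|k\cdot v|)_+\le\phi(v).
\]
Integrating first along the spheres $\hat k\cdot v=\text{const}$,
\[
\int_\Sp v\otimes v\,\phi_k\,dv=\frac{(1-2\rho|k|)_+^2}{L|k|}\big(\omega(I-\hat k\otimes\hat k)+O(1/A)\big).
\]
So~\eqref{eq:int} follows once we show that $\int|\phi-\sum_{k\in\cP}\phi_k|\,dv\ll A^{-1-c}$. The integrand is at most the number of $K_0$-resonances of $v$. (All resonances are now at length $L$.)

Let $\eps=A^{-1/(4d+1)}$ and $K=C\eps^{-2}$, with $C$ large. The resonances with $|k|\le\eps/\rho$ contribute $O(\eps/A)$. Next, consider pairs $k\neq k'$ of $K$-resonances of the same $v$. For $d=2$ there are none, since $1\le|k\wedge k'|\le2K^2/A$ is impossible. For $d\ge3$, a given pair occurs on a set of area $O(K^2L^{-2}|k\wedge k'|^{-1})$. The pairs with $\dist(k',\R k)\le1$ number $O((K/\rho)^{d+1})$ and have $|k\wedge k'|\gg1$. For given $k$ and dyadic $t\ge1$, there are $O(t^{d-1}K/\rho)$ vectors $k'$ with $t<\dist(k',\R k)\le2t$, and they have $|k\wedge k'|\ge t|k|$. Hence $\sum|k\wedge k'|^{-1}\ll(K/\rho)^{2d-2}$, and the pairs contribute $O(K^{2d}A^{-2})=O(\eps/A)$.

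It remains to consider $v\in\cR_A$ having a $K_0$-resonance $k$ with $|k|>\eps/\rho$ and no other $K$-resonance. We claim that a free segment $[x,x+Lv]$ keeps distance $(1-\eps)\rho$ from every hyperplane $H=\{k\cdot y=m\}$, $m\in\Z$. This gives $0\le\phi-\phi_k\ll\eps$, which finishes the proof because $|\cR_A|\ll1/A$.

Suppose the claim fails. Since $|\hat k\cdot v|\le K_0\rho/(\eps L)$, a subsegment of length $c\eps^2L$ stays within $(1-\eps/2)\rho$ of $H$. The open $\eps\rho/2$-neighbourhood in $H$ of its projection therefore misses $\cL\cap H$, which is a translate of $\cL\cap k^\perp$. The dual of this lattice is $P_{\hat k}\cL^*$. By flatness, there is a nonzero $\bar k\in P_{\hat k}\cL^*$ with $\eps\rho|\bar k|+\eps^2L|\bar k\cdot v|\ll1$. Choose $|t|\le\frac12$ with $\bar k+tk\in\cL^*$. The element of $\cP$ parallel to this vector is a second $K$-resonance, a contradiction.
\end{proof}

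Call $\xi\in\cL\setminus\{0\}$ \emph{clear} if no lattice point other than $0$ and $\xi$ lies within $3\rho$ of the segment $[0,\xi]$.

\begin{lemma}\label{lem:clear}
Fix a ball $B\subset B_1(0)$. If $a>0$ is small enough, and then $\rho$ is small enough, at most $0.45\vol(a\Lambda B)$ points of $\cL\cap a\Lambda B$ fail to be clear.
\end{lemma}

\begin{proof}
Let $L=a\Lambda$. Nonprimitive vectors have density $1-1/\zeta(d)<0.4$. So it suffices to show that only $O(aL^d)$ primitive vectors of length at most $L$ fail to be clear. Such a vector and a point obstructing it generate a lattice of rank two and covolume at most $V=3\rho L$. For $d=2$ we have $V=3a<1$, which is impossible.

For $d\ge3$, this lattice has a reduced basis: $|z_1|\le|z_2|$, $|z_1\cdot z_2|\le\frac12|z_1|^2$ and $|z_1||z_2|\le2V$. It contains $O(L^2/(|z_1||z_2|))$ vectors of length at most $L$. Given $z_1$, there are $O(|z_1|t^{d-1})$ choices of $z_2$ with $t<|z_2|\le2t$. Summing over dyadic $t$ and over $z_1$, the total is
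\[
\ll L^2\sum_{0<|z_1|^2\le2V}(V/|z_1|)^{d-2}\ll L^2V^{d-1}\ll aL^d.\qedhere
\]
\end{proof}

\section{Key estimates for the sequence of flights}
\label{sec:key}

The remaining dynamical input is contained in two lemmas.

\begin{lemma}[Regeneration]\label{lem:key}
The process $(\xi_j)_{j\ge0}$ can be realised on a probability space together with random times $0<t_0<t_1<\cdots$ such that the word $(\xi_0,\dots,\xi_{t_0-1})$ and the blocks $(\xi_{t_{i-1}},\dots,\xi_{t_i-1})$, $i\ge1$, are independent, and the blocks are identically distributed. The length $\ell$ and the sum $Z$ of a block satisfy
\begin{itemize}
\item[(a)] $\PP(t_0>n)+\PP(\ell>n)\ll e^{-cn}$;
\item[(b)] $\PP(\ell=2,\,Z=z)\gg\Lambda^{-d}$ for all $z\in\cL$ with $|z|\le c\Lambda$;
\item[(c)] $\PP(\ell=3,\,|Z|\le3\Lambda)\gg1$.
\end{itemize}
\end{lemma}

The second lemma plays the role of~\cite[Lemma~16]{SV07}.

\begin{lemma}\label{lem:key2}
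$\mu(|X_0|>A,\,|X_k|>A)\ll A^{-2-c}$ for all $k\ge1$, $A\ge1$.
\end{lemma}

Let $\bar\ell=\E\ell$, and let $\Psi$ be the sum of $|X_j|$ over a block. Write $\PP_*$ and $\E_*$ for the process restarted at $t_0$.

\begin{cor}\label{cor:block}
We have $\E Z=0$ and $\PP(\Psi>A)\ll A^{-2}$. For $0<|t|\le1$,
\[
\E e^{it\cdot Z/\Lambda}=1-\bar\ell\,(t\cdot\Sigma_\rho t)\log(1/|t|)+O(|t|^2).
\]
\end{cor}

\begin{proof}
The law of large numbers for the blocks and stationarity give
\begin{equation}\label{eq:kac}
\E_*\sum_{0\le j<\ell}\phi(\xi_j,\dots,\xi_{j+k})=\bar\ell\int\phi(\xi_0,\dots,\xi_k)\,d\mu
\end{equation}
for bounded $\phi$, and hence for integrable $\phi$. As $\xi_0$ is symmetric, $\E Z=0$.

Let $\Psi'$ be $\Psi$ with one largest term removed. By~\eqref{eq:kac} and Lemma~\ref{lem:flight}(a), $\PP(\Psi-\Psi'>A)\ll A^{-2}$. If $\Psi'>A$ and $\ell\le k$, then two terms exceed $A/k$. Take $k=\lceil C\log A\rceil$. Then~\eqref{eq:kac} and Lemmas~\ref{lem:key}(a) and~\ref{lem:key2} give $\PP(\Psi'>A)\ll A^{-2-c}$. This proves the tail bound, and H\"older's inequality gives $\E(\Psi\Psi')\ll1$.

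Now, with all sums taken over a block,
\[
\Big|e^{it\cdot Z/\Lambda}-1-\sum_j(e^{it\cdot X_j}-1)\Big|\le|t|^2\sum_{j<j'}|X_j||X_{j'}|\le|t|^2\Psi\Psi'.
\]
By symmetry and Proposition~\ref{prop:tail}, $\int(e^{it\cdot X_0}-1)\,d\mu=-(t\cdot\Sigma_\rho t)\log(1/|t|)+O(|t|^2)$. It remains to apply~\eqref{eq:kac}.
\end{proof}

\section{Proof of Lemmas~\ref{lem:key} and~\ref{lem:key2}}
\label{sec:pfkey}

We decompose the images of $\mu$ into regular pieces of wave fronts, called atoms. At each collision, a small atom gains a factor $\rho^{-1/2}$ in size and suffers a loss. The losses over $n$ collisions will be of order $C^n$, with $C$ independent of $\rho$, so the gain prevails.

A \emph{cell of size $r$}, where $r\le1$ is dyadic, is the radial projection to $\Sp$ of an open dyadic cube of side $r$ in a face of $[-1,1]^d$. A cell of size $r<1$ lies in a unique cell of size $2r$, its \emph{parent}. Derivatives at a point of $\Sp$ are computed in the chart given by orthogonal projection onto the tangent plane there.

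An \emph{atom} $\alpha=(Q,s)$ of size $r$ consists of a cell $Q$ of size $r$ and a smooth map $s:Q\to\R^d$ with $s(v)\perp v$ and $|s|<1$. Writing $\gamma=(1-|s|^2)^{1/2}$ and $p=s+\gamma v$, we require that
\begin{itemize}
\item[(A1)] $P_vDs(v)$ is symmetric on $v^\perp$, and $(p(v)-p(v'))\cdot(v-v')\ge0$ for $v,v'\in Q$;
\item[(A2)] $\|Ds\|\le1/r$, $\|D^2s\|\le1/r$ and $\sup\gamma\le4\inf\gamma$.
\end{itemize}
The symmetry in (A1) says that the rays $t\mapsto\rho s(v)+tv$ are normal to a wave front. By~\eqref{eq:ps},
\begin{equation}\label{eq:semi}
(s(v)-s(v'))\cdot(v-v')\ge-|v-v'|^2.
\end{equation}
Put $\gamma(\alpha)=\inf\gamma$, and let $\nu_\alpha$ be the law of $(p(v),v)\in M$ when $v$ is uniform in $Q$. The distance between two atoms over the same cell is $\sup|s-s'|\le2$.

\subsection{Grazing collisions}

In this subsection we keep track only of upper bounds for densities, so the shape of the pieces is irrelevant. Consider a measurable set of rays, normal to a wave front, that arrive at the scatterer centred at $0$. Denote the arrival points, velocities and curvature operators by $\rho p$, $v$ and $\cB$. A measure on this set is a \emph{beam of weight $w$} if
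\begin{itemize}
\item[(B1)] its density with respect to cross-sectional area on arrival is at most $w\rho^{1-d}$, and $(p-p')\cdot(v-v')\ge0$ for any two rays;
\item[(B2)] either all rays have the same direction $e$ (a \emph{plane} beam), or there is a point $z$ such that each ray admits a number $t\ge c_0$ with
\begin{equation}\label{eq:source}
|\rho p-tv-z|\le2\rho,\qquad\cB\ge(2t)^{-1}.
\end{equation}
\end{itemize}
The virtual source $z$ ties the spread of the directions to a lower bound for the curvature. For dyadic $\delta\le1$, write $\gamma\approx\delta$ if $\delta/2<\gamma\le\delta$.

\begin{prop}\label{prop:beam}
Restrict a beam of weight $w$ to the rays that collide with $\gamma\approx\delta$.
\begin{itemize}
\item[(a)] The restriction has mass $O(w\delta)$. The rays whose outgoing velocity lies in $\cR_A$ have mass $O(w\delta/A)$.
\item[(b)] At the next collision, the restriction splits into beams, one for each scatterer reached, of total weight $O(w\delta\log(2/\delta))$.
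\end{itemize}
\end{prop}

\begin{proof}
Put $\beta=\delta$ for a plane beam. Otherwise put $\beta=\delta+\rho/|z|$ and $e=-\hat z$, and note that $\frac12\le t/|z|\le\frac32$. The outgoing velocities $v^+=v+2\gamma p$ lie in $B_{C\beta}(e)$. All eigenvalues of $\cB^+=\cB+\Theta$ are at least $c\beta/\rho$, and the largest is at least $2/(\rho\delta)$. Hence
\begin{equation}\label{eq:det}
\det(\rho\cB^+)\gg\frac{\beta^{d-2}}\delta,\qquad
\det(I+\tau\cB^+)\gg\frac\tau{\rho\delta}\Big(1+\frac{\tau\beta}\rho\Big)^{d-2}.
\end{equation}
By (B1) and~\eqref{eq:co}, distinct rays have distinct $v^+$. So the distribution of $v^+$ has density $O(w\delta\beta^{2-d})$, and (a) follows from Lemma~\ref{lem:flight}(a).

For (b), we first find a source for the outgoing rays. For a plane beam, take $z^+=-\rho e/\delta$ and $t^+=\rho/\delta$, so that $\rho p-t^+v^+-z^+=(1-2\gamma/\delta)\rho p$. Otherwise take $z^+=\vartheta z$ and $t^+=\vartheta t$, where $\vartheta=(1+\delta|z|/\rho)^{-1}$. Then
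\[
\rho p-t^+v^+-z^+=\vartheta(\rho p-tv-z)+(1-\vartheta)\Big(1-\frac{2\gamma t}{\delta|z|}\Big)\rho p.
\]
In both cases this vector has length at most $2\rho$, and $\cB^+\ge\cB+\delta/\rho\ge(2t^+)^{-1}$. After translating by $-\xi$, the rays that next hit the scatterer at $\xi$ therefore satisfy~\eqref{eq:source}, with $z^+-\xi$ and $t^++\tau$ in place of $z$ and $t$. The monotonicity in (B1) persists by~\eqref{eq:fl} and~\eqref{eq:co}. So these rays form a beam.

Let $L/2<|\xi|\le L$ and $R=\rho+L\beta$. By~\eqref{eq:det}, the new beam has weight $O(w\delta/(\Lambda LR^{d-2}))$. Moreover, $\xi$ lies within $CR$ of the line $\R e$, and $L\ll\Lambda\delta^{-2d}$ by Lemma~\ref{lem:flight}(b). By Lemma~\ref{lem:flight}(c), the total weight is at most a constant times $w\delta$ times
\begin{equation}\label{eq:sumL}
\sum_{\substack{L\text{ dyadic}\\ c_0\le L\le C\Lambda\delta^{-2d}}}\min\{1,\rho+L/\Lambda\}\ll\log(2/\delta).
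\end{equation}
This proves (b).
\end{proof}

\begin{cor}\label{cor:graze}
There exists $C_0\ge2$ such that for all $n\ge1$, $A\ge1$ and all atoms $\alpha$ of size $r\ge\rho^{1/2}$,
\begin{itemize}
\item[(a)] $\int(\gamma_1\cdots\gamma_n)^{-1/2}\,d\mu\le C_0^n$ and $\int(\gamma_1\cdots\gamma_n)^{-1/2}\,d\nu_\alpha\le C_0^nr^{1-d}$;
\item[(b)] $\mu(|X_0|>A,\,|X_n|>A)\le C_0^nA^{-2-1/(2d)}$.
\end{itemize}
\end{cor}

\begin{proof}
By~\eqref{eq:mu}, $\mu$ is an average over $v_0\in\Sp$ of plane beams of weight $1/\omega$ arriving at collision number $1$. Iterating Proposition~\ref{prop:beam},
\[
\mu(\gamma_j\approx\delta_j\text{ for }1\le j\le n)\le C^n\prod_{j=1}^n\delta_j\log(2/\delta_j).
\]
This gives (a) for $\mu$.

For an atom, the inverse curvature operator at $\rho s(v)+tv$ is $t+\rho P_vDs$, whose eigenvalues lie in $[t/2,2t]$ when $t\ge c_0$. So the rays reaching $\xi$ form a beam with source $-\xi$ and weight $O(r^{1-d}(\rho/|\xi|)^{d-1})$. If $\gamma_1\approx\delta_1$, then $|\xi|\ll\Lambda\delta_1^{-2d}$. By Lemma~\ref{lem:flight}(c) with $R=L$ and~\eqref{eq:sumL}, the beams concerned have total weight $O(r^{1-d}\log(2/\delta_1))$. Now continue as before.

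On the event in (b), we have $v_0,v_n\in\cR_{A/2}$ and $\gamma_n\ll A^{-1/(2d)}$. The plane beams with $v_0\in\cR_{A/2}$ have total weight $O(1/A)$, so their descendants at collision $n$ have total weight at most $C^n/A$. Apply Proposition~\ref{prop:beam}(a) and sum over $\delta\ll A^{-1/(2d)}$.
\end{proof}

\subsection{The image of an atom}

Fix an atom $\alpha=(Q,s)$ of size $r$ and put $\tilde r=\min\{1,r\rho^{-1/2}\}$. For $v\in Q$, let $\xi(v)$, $p_1$, $v_1$ and $\gamma_1$ describe the next collision. Let $\rho(1+h(v))$ be the distance from the flight to $\cL\setminus\{0,\xi(v)\}$, and define the \emph{margin}
\[
m(v)=\min\{\tilde r,\ h(v),\ \rho^{-1/2}\dist(v,\partial Q)\}.
\]
For $z\in\cL$, let $b_z(v)=s(v)-P_vz/\rho$. The line of flight passes at distance $\rho|b_z(v)|$ from $z$.

\begin{prop}\label{prop:margin}
We have $\gamma_1>0$ and $h>0$ almost everywhere on $Q$. Moreover, $\nu_\alpha(m<t\gamma_1^{2d+1}\tilde r)\ll t$ for $0<t\le1$.
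\end{prop}

\begin{proof}
Almost every direction has finite flights by Lemma~\ref{lem:flight}(a). A ray can come within $2\rho$ of $z\ne0$ only if $v\in\Omega_z=Q\cap B_{C\rho/|z|}(\hat z)$. On $\Omega_z$, by~\eqref{eq:semi},
\begin{equation}\label{eq:Db}
Db_z\,w\cdot w\ge(z\cdot v/\rho-1)|w|^2\ge\frac{|z|}{2\rho}|w|^2\quad\text{for $w\perp v$.}
\end{equation}
In particular, $\Omega_z\cap\{|b_z|=1\}$ is a hypersurface, which gives the first assertion.

Let $0<h_0\le1$ and $\chi(x)=\min\{(x-1)_+,h_0\}$. By~\eqref{eq:Db}, the tangent vector field $\chi(|b_z|)b_z/|b_z|$ has nonnegative divergence on $\Omega_z$. Its divergence is at least $|z|/(2\rho)$ where $1<|b_z|<1+h_0$. The divergence theorem gives
\[
|\Omega_z\cap\{1<|b_z|<1+h_0\}|\ll h_0\frac\rho{|z|}\min\Big\{r,\frac\rho{|z|}\Big\}^{d-2}.
\]
There are $O(L(1+(Lr)^{d-1}))$ points with $L/2<|z|\le L$ and $\Omega_z\ne\emptyset$. Together they contribute $\nu_\alpha$-measure $O(h_0(\rho/r+L/\Lambda))$. Summing over dyadic $L$ and using $\rho\log\Lambda\ll\rho^{1/2}$, we obtain
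\[
\nu_\alpha(h<h_0,\ |\xi|\le A\Lambda)\ll h_0A/\tilde r\quad\text{for $A\ge1$.}
\]
By Lemma~\ref{lem:flight}(b), it follows that $\nu_\alpha(h<t\gamma_1^{2d+1}\tilde r,\ \gamma_1\approx\delta)\ll t\delta$, and we sum over $\delta$. Finally, $\rho^{-1/2}\dist(v,\partial Q)<t\tilde r$ implies $\dist(v,\partial Q)<tr$, which has probability $O(t)$.
\end{proof}

Let $U_\xi$ be the open set of $v\in Q$ with $\xi(v)=\xi$, $\gamma_1>0$ and $h>0$. Put $\eta=\rho/|\xi|$. For $v,v'\in U_\xi$, (A1), \eqref{eq:fl} and~\eqref{eq:co} give
\begin{equation}\label{eq:two}
|v-v'|\le2\eta|p_1-p'_1|,\qquad|p_1-p'_1|\le|v_1-v'_1|/\gamma_1.
\end{equation}
So $\Phi:v\mapsto v_1$ is a diffeomorphism from $U_\xi$ onto an open set $W_\xi$. Let $\Gamma$ be its inverse. The image under $T$ of $\nu_\alpha$ restricted to $U_\xi$ is described by the map $s_\xi(v_1)=P_{v_1}p_1$ on $W_\xi$ and the density
\[
f_{\alpha,\xi}=|Q|^{-1}|\det D\Gamma|.
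\]
The map $s_\xi$ satisfies (A1). Say that a pair $(\xi,Q')$ is \emph{admissible} for $\alpha$ if $Q'$ is a cell contained in $W_\xi$ and $s_\xi|_{Q'}$ satisfies (A2). Then $(Q',s_\xi|_{Q'})$ is an atom, the \emph{successor} of $\alpha$ along $(\xi,Q')$.

\begin{prop}\label{prop:local}
There exists $C_1>0$ with the following property. Let $v\in U_\xi$ and $\sigma=\gamma_1(v)^7m(v)$. Let $Q'$ be a cell of size $r'$ containing $\Phi(v)$, and let $\alpha'$ be an atom over $Q$ at distance $\eps$ from $\alpha$. If $r'+\sqrt\eps\le\sigma/C_1$, then $(\xi,Q')$ is admissible for $\alpha'$ and
\[
\inf_{Q'}f_{\alpha',\xi}\ge\big(1-C_1(r'+\sqrt\eps)/\sigma\big)f_{\alpha,\xi}(\Phi(v)).
\]
\end{prop}

\begin{proof}
Write $\gamma=\gamma_1(v)$, $m=m(v)$ and $v_1=\Phi(v)$.

\medskip\noindent\textbf{Step 1} We show that $W_\xi$ contains the cap $\Sp\cap B_{c\gamma^2m}(v_1)$, and that $\gamma_1\in[\gamma/2,2\gamma]$ there. Suppose that $v'\in U_\xi$ has its image in this cap. By~\eqref{eq:two}, $|p_1-p'_1|\le c\gamma m$ and $|v-v'|\le2c\eta\gamma m$. So the two lines of flight stay within $Cc\rho m$ of each other between the scatterers. For small $c$, this gives $\gamma_1(v')\in[\gamma/2,2\gamma]$ and $m(v')\ge m/2$. Thus all such $v'$ lie in a compact subset of $U_\xi$. The intersection of $W_\xi$ with the cap is therefore closed as well as open in the cap, which is connected.

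\medskip\noindent\textbf{Step 2} We show that at $v_1$,
\begin{equation}\label{eq:der}
\|Ds_\xi\|+\|D^2s_\xi\|+\|D\log f_{\alpha,\xi}\|\ll\gamma^{-7}/\tilde r.
\end{equation}
Let $J(v)=(v,b_\xi(v))$. Then $\Phi=S\circ J$ and $s_\xi\circ\Phi=S_1\circ J$, where $S(v,b)=v_1$ and $S_1(v,b)=p_1-\gamma_1v_1$ are given by
\[
\gamma_1=(1-|b|^2)^{1/2},\qquad p_1=b-\gamma_1v,\qquad v_1=v+2\gamma_1p_1.
\]
The first and second derivatives of $S$ and $S_1$ are $O(\gamma^{-1})$ and $O(\gamma^{-3})$ respectively. Let $Y=J\circ\Gamma$. Since $b_\xi=P_vp_1$, it follows from~\eqref{eq:two} that $\|D\Gamma\|\ll\eta/\gamma$ and $\|DY\|\ll1/\gamma$. Also $\|D^2J\|\ll1/r+1/\eta$. Hence
\begin{align*}
E_0&:=D^2J[D\Gamma,D\Gamma]=O(\gamma^{-2}/\tilde r),\\
E_1&:=D^2\Phi[D\Gamma,D\Gamma]=D^2S[DY,DY]+DS\,E_0=O(\gamma^{-5}/\tilde r).
\end{align*}
Differentiating $\Phi\circ\Gamma=\mathrm{id}$ twice gives $D^2\Gamma=-D\Gamma\,E_1$. So the derivative of $\log|\det D\Gamma|$ in the direction $w$ is $-\tr E_1[w,\cdot\,]$, and $D^2Y=E_0-DY\,E_1=O(\gamma^{-6}/\tilde r)$. As $s_\xi=S_1\circ Y$, this proves~\eqref{eq:der}.

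\medskip\noindent\textbf{Step 3} Primes on maps now refer to $\alpha'$. The ray of $\alpha'$ with direction $v$ is a translate of that of $\alpha$ by at most $\rho\eps$. Hence it reaches $\xi$, with $\gamma'_1\ge\gamma/2$ and margin at least $m/2$, and $|\Phi'(v)-v_1|\ll\eps/\gamma$. Taylor's formula over the distance $\sqrt{\rho\eps}\le\dist(v,\partial Q)$ gives
\[
\|Ds'(v)-Ds(v)\|\ll\sqrt{\eps/\rho}+\sqrt{\rho\eps}/r.
\]
So $\|(DJ'-DJ)D\Gamma\|\ll\sqrt\eps/(\gamma\tilde r)$, and in the chart at $v_1$,
\begin{align*}
D\Phi'\,D\Gamma-I&=(DS(J')-DS(J))DY+DS(J')(DJ'-DJ)D\Gamma\\
&=O(\gamma^{-4}\sqrt\eps/\tilde r).
\end{align*}
Therefore $f_{\alpha',\xi}(\Phi'(v))=(1+O(\sqrt\eps/\sigma))f_{\alpha,\xi}(v_1)$. For large $C_1$, the cell $Q'$ lies in the cap about $\Phi'(v)$ provided by Step~1 for $\alpha'$. On this cap, Step~2 bounds the derivatives of $s'_\xi$ and $\log f_{\alpha',\xi}$ by $C/\sigma\le1/r'$. Both assertions follow.
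\end{proof}

\begin{prop}\label{prop:contr}
Let $\alpha,\alpha'$ be atoms over $Q$ at distance $\eps$, with successors $\alpha_1,\alpha'_1$ along the same pair $(\xi,Q')$. Then the distance between $\alpha_1$ and $\alpha'_1$ is $O((\rho/\gamma(\alpha_1))^{1/2}\eps)$.
\end{prop}

\begin{proof}
Let $v,v'$ be the two preimages of $v_1\in Q'$. By \eqref{eq:fl}--\eqref{eq:ps} and~\eqref{eq:semi},
\[
0\ge-\eps|v-v'|+\Big(\frac1{2\eta}-1\Big)|v-v'|^2+\gamma_1|p_1-p'_1|^2.
\]
Hence $\gamma_1|p_1-p'_1|^2\ll\rho\eps^2$, and $|s_\xi(v_1)-s'_\xi(v_1)|\le|p_1-p'_1|$.
\end{proof}

\begin{prop}\label{prop:full}
There is a dyadic constant $r_*$ with the following property. Suppose that $r\ge\rho^{1/2}$, that $\xi$ is clear, and that $\hat\xi\in Q$ with $\dist(\hat\xi,\partial Q)\ge2\rho^{1/2}$. Let $Q'$ be a cell of size $r_*$ with $\dist(\hat\xi,Q')\ge\frac12$. Then $(\xi,Q')$ is admissible for $\alpha$, and $f_{\alpha,\xi}\gg\eta^{d-1}$ on $Q'$.
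\end{prop}

\begin{proof}
Any ray of $\alpha$ meeting the interior of the scatterer at $\xi$ has $|v-\hat\xi|\ll\eta$, so $v\in U_\xi$ and $m(v)=1$. By Brouwer's theorem, there is $v$ near $\hat\xi$ that is parallel to $\xi-\rho s(v)$. For this ray, $b_\xi(v)=0$ and $v_1=-v$. So $W_\xi$ meets the connected set $\{v_1\in\Sp:|v_1-\hat\xi|\ge\frac12\}$. At each common point, $\gamma_1=|v_1-v|/2\ge\frac15$, so Step~1 above shows that $W_\xi$ contains the whole set. Proposition~\ref{prop:local} with $\alpha'=\alpha$ gives admissibility if $r_*\le5^{-7}/C_1$. The lower bound holds because $\|D\Phi\|\ll1/r+1/\eta\ll1/\eta$.
\end{proof}

We take $r_*$ small enough that cells of this size have diameter at most $\frac1{10}$, and fix one such cell $Q_*$.

\subsection{A chain of atoms}

We construct random atoms $\alpha_j$, over cells $Q_j$ of size $r_j$, and random vectors $\xi_j$, such that $\alpha_{j+1}$ is the successor of $\alpha_j$ along $(\xi_j,Q_{j+1})$. Let $\cF_j$ be generated by $\alpha_0$ and $(\xi_i,Q_{i+1})$, $i<j$.

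For $0\le i\le j$, let $\cA_{i,j}$ be the set of atoms over $Q_j$ obtained from \emph{some} atom over $Q_i$ by taking successors along $(\xi_i,Q_{i+1}),\dots,(\xi_{j-1},Q_j)$. Thus $\cA_{j,j}$ consists of all atoms over $Q_j$, and
\[
\cA_{-1,j}:=\{\alpha_j\}\subset\cA_{0,j}\subset\dots\subset\cA_{j,j}.
\]
For a cell $Q'$ of size $r'$, let $i=i(j,r')$ be the largest index in $\{-1,\dots,j\}$ with
\begin{equation}\label{eq:look}
\diam\cA_{i,j}\le2(r'/r_*)^2.
\end{equation}
Note that $i(j,r')=j$ when $r'\ge r_*$. Define
\[
\uf(\xi,Q')=(1-r')\inf_{\alpha\in\cA_{i,j}}\inf_{Q'}f_{\alpha,\xi}
\]
if $(\xi,Q')$ is admissible for every $\alpha\in\cA_{i,j}$, and $\uf(\xi,Q')=0$ otherwise. This vanishes when $r'=1$, and does not decrease on passing to a subcell. By Proposition~\ref{prop:local} and~\eqref{eq:look},
\begin{equation}\label{eq:uf}
(1-Cr'/\sigma)f_{\alpha_j,\xi}(v_1)\le\uf(\xi,Q')\le f_{\alpha_j,\xi}(v_1)\quad\text{for $v_1\in Q'\cap W_\xi$,}
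\end{equation}
where $\sigma=\gamma_1^7m$ is evaluated at $\Gamma(v_1)$. For a cell $Q'$ with parent $Q''$, set
\begin{equation}\label{eq:trans}
\PP(\xi_j=\xi,\,Q_{j+1}=Q'\mid\cF_j)=|Q'|\big(\uf(\xi,Q')-\uf(\xi,Q'')\big).
\end{equation}
We say that step $j$ \emph{looks back to time} $i_j=i(j,r_{j+1})$.

By~\eqref{eq:uf}, the differences in~\eqref{eq:trans} telescope to $f_{\alpha_j,\xi}$ almost everywhere. So the probabilities sum to one, and
\[
\E\big(1_{\{\xi_j=\xi\}}\nu_{\alpha_{j+1}}\mid\cF_j\big)=T_*(1_{\{\kappa=\xi\}}\nu_{\alpha_j}).
\]
Iterating this identity gives the following.
\begin{itemize}
\item[($\ast$)] Let $n\ge j$. Sample a point from $\nu_{\alpha_n}$ and apply $T^{j-n}$. Conditionally on $\cF_j$, the resulting point has law $\nu_{\alpha_j}$. Its orbit visits $\alpha_j,\dots,\alpha_n$ with flights $\xi_j,\dots,\xi_{n-1}$.
\end{itemize}

The chain can start from any fixed atom. It can also \emph{start from $\mu$}, as follows. Under $\mu$, the point $p$ is uniform and $v$ has conditional density $(p\cdot v)_+/\omega$. Given $p$, let $\uf(Q)$ be the infimum of this density on $Q$ if $Q$ has size $r<1$ and $(Q,v\mapsto P_vp)$ is an atom, and let $\uf(Q)=0$ otherwise. Then $\uf(Q)\ge p\cdot v/\omega-Cr$ for $v\in Q$. Choosing $Q_0$ by the rule~\eqref{eq:trans} gives a random atom with $\E\nu_{\alpha_0}=\mu$ and $\PP(r_0<t)\ll t$. By ($\ast$), the sequence $(\xi_j)$ then has the same law as $(\kappa\circ T^j)$.

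Let $\lambda=\frac12\log(1/\rho)$ and $u_j=\log(1/r_j)$. Define the \emph{losses}
\[
y_{j+1}=\log\max\{\tilde r_j/r_{j+1},\ 1/\gamma(\alpha_{j+1})\}\ge0,\qquad
V_{j,n}=u_j+y_{j+1}+\dots+y_{j+n}.
\]
Then $u_{j+1}\le u_j-\min\{u_j,\lambda\}+y_{j+1}$, and so
\begin{equation}\label{eq:drift}
\sum_{i=j}^{j+n}\min\{u_i,\lambda\}\le V_{j,n}.
\end{equation}

\begin{prop}\label{prop:loss}
There exist $\theta>0$ and $C_2\ge C_0$ such that for all $n\ge1$,
\begin{itemize}
\item[(a)] $\E e^{\theta V_{0,n}}\le C_2^n$ if the chain starts from $\mu$;
\item[(b)] $\E(e^{\theta V_{j,n}}\mid\cF_j)\le C_2^nr_j^{-d}$ on $\{r_j\ge\rho^{1/2}\}$, for any start.
\end{itemize}
\end{prop}

\begin{proof}
Let $d'=2d+8$ and $\Xi_{j+1}=\max\{1,\gamma(\alpha_{j+1})^{d'}\tilde r_j/r_{j+1}\}$. Condition on $\cF_j$, and sample $v_1$ uniformly in $Q_{j+1}$. By~\eqref{eq:uf} and~\eqref{eq:trans}, the conditional probability that $r_{j+1}<t\sigma$, given $\xi_j$ and $v_1$, is $O(t)$. If $\Xi_{j+1}>t^{-2}\ge1$, then $r_{j+1}<t\sigma$ or $m<t\gamma_1^{2d+1}\tilde r_j$. By Proposition~\ref{prop:margin}, this has probability $O(t)$. Hence $\E(\Xi_{j+1}^{1/4}\mid\cF_j)\ll1$.

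Now $e^{y_i}\le\Xi_i\,\gamma(\alpha_i)^{-d'}$. Take $\theta=1/(4d')$. By the Cauchy--Schwarz inequality, it suffices to bound the expectations of
\[
r_j^{-2\theta}\prod_{i=j+1}^{j+n}\Xi_i^{2\theta}\qquad\text{and}\qquad\prod_{i=j+1}^{j+n}\gamma(\alpha_i)^{-1/2}.
\]
The first is handled by successive conditioning. The second is handled by ($\ast$), (A2) and Corollary~\ref{cor:graze}(a).
\end{proof}

\subsection{Completion of the proof of Lemmas~\ref{lem:key} and~\ref{lem:key2}}

In each of the next two proofs, we choose a constant $\bar r\le r_*$ and then decrease $\rho_0$ so that $\rho^{1/2}\le\bar r$.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Call $t$ a \emph{regeneration time} if $Q_t=Q_*$ and $i_j\ge t$ for all $j\ge t$. Let the chain start from $\mu$ or from an atom over $Q_*$. By Proposition~\ref{prop:loss}, there is a constant $K$ such that the event
\[
\mathcal G_n=\{V_{0,k}\le Kk\text{ for all }k\ge n\}
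\]
has probability $1-O(e^{-n})$. Choose $\bar r$ with $\log(1/\bar r)\ge10K$.

\medskip\noindent\textbf{Step 1} (Reaching $Q_*$.) For each of the finitely many cells $Q$ of size at least $\bar r$, choose a ball $B_Q\subset B_1(0)$ whose radial projection has diameter at most $\frac1{10}$ and closure in $Q$. Do this so that $B_{-Q}=-B_Q$. Fix $a\le1$ such that Lemma~\ref{lem:clear} applies to all these balls.

Suppose that $Q_j=Q$, that $\xi\in a\Lambda B_Q$ is clear, and that $Q'$ has size $r_*$ with $\dist(\hat\xi,Q')\ge\frac12$. Proposition~\ref{prop:full} applies to every atom over $Q$. Thanks to the factor $1-r'$ in the definition of $\uf$,
\begin{equation}\label{eq:minor}
\PP(\xi_j=\xi,\,Q_{j+1}=Q'\mid\cF_j)\ge|Q'|\,r_*\inf_{\alpha\in\cA_{j,j}}\inf_{Q'}f_{\alpha,\xi}\gg\Lambda^{-d}.
\end{equation}
There are at least $c\Lambda^d$ clear vectors in $a\Lambda B_Q$. Also, for any two points of $\Sp$ there is a third at distance at least $\sqrt2$ from both. Hence, with conditional probability bounded below, the chain moves from $Q$ to $Q_*$ in exactly two steps, through another cell of size $r_*$ and with flights of length at most $\Lambda$. In the same way it moves from $Q_*$ to $-Q_*$ in one step.

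Call $t$ a \emph{candidate} if $Q_t=Q_*$ and $Q_{t+1}=-Q_*$. We have found a constant $\pi_1>0$ such that, on $\{r_j\ge\bar r\}$, the time $j+2$ is a candidate with conditional probability at least $\pi_1$.

\medskip\noindent\textbf{Step 2} (Existence of regeneration times.) On $\mathcal G_n$, by~\eqref{eq:drift}, at most $n/10$ times $j\le n$ have $r_j<\bar r$. So for large $n$, at least $n/5$ multiples of $3$ in $[0,n-2]$ have $r_j\ge\bar r$. By Step~1 and the exponential Markov inequality, there are at least $\pi_1n/10$ candidates in $[1,n]$ with probability $1-O(e^{-cn})$.

Suppose that a candidate $t$ is not a regeneration time. Since $i_t=t$, we have $i_j<t$ for some $j>t$. This means that $\diam\cA_{t,j}>2(r_{j+1}/r_*)^2$. Compare each member of $\cA_{t,j}$ with $\alpha_j$ using Proposition~\ref{prop:contr}. With $y=y_{t+1}+\dots+y_{j+1}$, we get
\[
\diam\cA_{t,j}\le4(Ce^{-\lambda})^{j-t}e^y,\qquad r_{j+1}/r_*\ge e^{-y}.
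\]
For small $\rho_0$, it follows that
\begin{equation}\label{eq:fail}
y_{t+1}+\dots+y_{j+1}\ge\lambda(j+1-t)/12.
\end{equation}
If $t\le n$ and $\mathcal G_n$ holds, this forces $j+1\le2n$ once $\lambda>24K$. Working from left to right, cover the failing candidates in $[1,n]$ by disjoint intervals $[t,j]$ of this kind. By~\eqref{eq:fail}, these intervals contain at most $12V_{0,2n}/\lambda\le24Kn/\lambda$ integers in total. This is less than $\pi_1n/10$ for small $\rho_0$. Hence
\begin{equation}\label{eq:regen}
\PP(\text{no regeneration time in }[1,n])\ll e^{-cn}.
\end{equation}

\medskip\noindent\textbf{Step 3} (Independence.) For $t\le i\le j$, the set $\cA_{i,j}$ is determined by the path $(Q_t,\xi_t,\dots,\xi_{j-1},Q_j)$. So whether a finite path starting at time $t$ looks back before $t$ is a property of that path alone. If it does not, then its conditional probability given $\cF_t$, computed from~\eqref{eq:trans}, is also a function $W$ of the path alone. In particular, on $\{Q_t=Q_*\}$, the conditional probability that $t$ is a regeneration time is a number $\pi_0$ that depends neither on $t$ nor on the past. By~\eqref{eq:regen} with $n$ a large constant, $\pi_0\gg1$.

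Call a finite path from $Q_*$ to $Q_*$ \emph{irreducible} if it does not look back before its start, but looks back before each of its intermediate visits to $Q_*$. Let $t_0<t_1<\cdots$ be the positive regeneration times. If $t$ is a regeneration time, then the earlier ones are determined by the history up to $t$, and the paths between them are irreducible. Consequently, the probability of a given history up to $t_0$ followed by irreducible paths $w_1,\dots,w_k$, ending at $t_k$, factorises as
\[
\PP(\text{history})\,W(w_1)\cdots W(w_k)\,\pi_0.
\]
For the chain started over $Q_*$, \eqref{eq:regen} shows that $\pi_0\sum_wW(w)=\pi_0$, where the sum is over irreducible paths. It also shows that the paths longer than $n$ contribute $O(e^{-cn})$ to this sum. So $W$ is a probability distribution on irreducible paths, with exponential tails. For the chain started from $\mu$, this proves the independence statement and~(a).

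\medskip\noindent\textbf{Step 4} (Short blocks.) Let $B=a\Lambda B_{Q_*}$ and $z\in\cL$ with $|z|\le c\Lambda$. If $c$ is small, then $B\cap(B+z)$ contains at least $0.95\vol B$ lattice points. By Lemma~\ref{lem:clear}, for at least $0.05\vol B\gg\Lambda^d$ of these points $\xi$, both $\xi\in B$ and $z-\xi\in-B$ are clear. Each path $(Q_*,\xi,-Q_*,z-\xi,Q_*)$ is irreducible, and has $W\gg\Lambda^{-2d}$ by~\eqref{eq:minor}. This proves (b). For (c), go from $Q_*$ to $-Q_*$ and return in two steps as in Step~1.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key2}]
If $C_0^k\le A^{1/(4d)}$, use Corollary~\ref{cor:graze}(b). Otherwise, start the chain from $\mu$, and choose $\bar r$ so that $\vartheta:=C_2\bar r^\theta\le C_0^{-12d}$. By~\eqref{eq:drift} and Proposition~\ref{prop:loss}(a),
\[
\PP(r_1,\dots,r_k<\bar r)\le\vartheta^k\le A^{-3}.
\]
On the complementary event, let $j$ be the last time in $[1,k]$ with $r_j\ge\bar r$. For each fixed $j$, on $\{r_j\ge\bar r\}$ we have
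\begin{align*}
\PP(r_{j+1},\dots,r_k<\bar r\mid\cF_j)&\ll\vartheta^{k-j},\\
\PP(|X_k|>A\mid\cF_j)&\le\nu_{\alpha_j}(\gamma_{k-j+1}\le CA^{-1/(2d)})\ll C_0^{k-j}A^{-1/(4d)}.
\end{align*}
The first bound comes from~\eqref{eq:drift} and Proposition~\ref{prop:loss}(b). The second comes from Lemma~\ref{lem:flight}(b) and Corollary~\ref{cor:graze}(a). The conditional probability of both events is at most the geometric mean of these bounds. Since $X_0$ is $\cF_j$-measurable,
\[
\mu(|X_0|>A,\,|X_k|>A)\ll A^{-3}+A^{-2-1/(8d)}\sum_{j=1}^k(C_0\vartheta)^{(k-j)/2}\ll A^{-2-1/(8d)}.\qedhere
\]
\end{proof}

\section{Proof of the main results}
\label{sec:main}

Let $\ell_i$, $Z_i$ and $\Psi_i$ refer to the $i$'th block, and put
\[
H_n(N)=\sum_{k\ge0}\PP(\ell_1+\dots+\ell_k=n,\ Z_1+\dots+Z_k=N).
\]
Write $b_n=\sqrt{n\log n}=a_n/\Lambda$. In the next two proofs, $o(1)$ is uniform in $\rho\in(0,\rho_0]$ and $N\in\cL$. By~\eqref{eq:Sigma}, $\Sigma_\rho$ and $\Sigma_\rho^{-1}$ are bounded.

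\begin{prop}\label{prop:H}
As $n\to\infty$,
\[
H_n(N)=\bar\ell^{-1}a_n^{-d}\big(g_\rho(N/a_n)+o(1)\big)+H^\flat_n(N),
\]
where $H_n^\flat\ge0$ and $\sum_NH^\flat_n(N)\ll e^{-cn}$.
\end{prop}

\begin{proof}
For a function $H$ on $\cL$, write $\widehat H(t)=\sum_NH(N)e^{it\cdot N/\Lambda}$. This is a function on the torus $\T=\R^d/(2\pi\Lambda\cL^*)$, on which $\|t\|$ denotes the distance to $0$. We have
\[
\sum_{n\ge0}z^n\widehat H_n(t)=(1-R(z,t))^{-1},\qquad R(z,t)=\E\big(z^\ell e^{it\cdot Z/\Lambda}\big).
\]
By Lemma~\ref{lem:key}(a), Corollary~\ref{cor:block} and H\"older's inequality, $R$ is analytic in $|z|<1+c$. Moreover, $R$ and $\partial_zR$ are Lipschitz in $(z,t)$ there, uniformly in $\rho$.

Fix a basis of $\cL$. Let $U$ be the law of the sum of two independent lattice points, each uniform among those whose coordinates have modulus at most $c\Lambda$. Then $\widehat U$ is a product of Fej\'er kernels, so
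\[
0\le\widehat U(t)\le1-c\min\{1,\|t\|^2\},\qquad\int_\T\widehat U\,dt=(2\pi\Lambda)^dU(0)\ll1.
\]
By Lemma~\ref{lem:key}(b), $\PP(\ell=2,Z=N)\ge\pi_2U(N)$ for a constant $\pi_2>0$.

For $|z|=1$ we deduce that $1-\operatorname{Re}R(z,t)\ge\pi_2(1-\widehat U(t))$. So if $R(z,t)$ is close to $1$, then $\|t\|$ is small. Lemma~\ref{lem:key}(b,c) then forces $z^2$ and $z^3$, and hence $z$, to be close to $1$. By the Lipschitz bound, for every $\delta>0$ there is therefore $c_\delta>0$, independent of $\rho$, such that
\begin{equation}\label{eq:aper}
|1-R(z,t)|\ge c_\delta\quad\text{if $1\le|z|\le1+c_\delta$ and $\max\{|z-1|,\|t\|\}\ge\delta$.}
\end{equation}
Also $|R|<1$ for $|z|<1$.

On a fixed neighbourhood of $(1,0)$, we have $|\partial_zR-\bar\ell|\le\frac12$. By Rouch\'e's theorem, for small $t$ there is exactly one zero $z(t)$ of $1-R(\cdot,t)$ near $1$. By Corollary~\ref{cor:block},
\[
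z(t)=1+(1+o(1))\,(t\cdot\Sigma_\rho t)\log(1/|t|)\quad\text{as $t\to0$.}
\]
Using~\eqref{eq:aper} and the residue theorem on a circle of fixed radius greater than $1$, we find $\delta>0$ such that
\begin{equation}\label{eq:res}
\widehat H_n(t)=\frac{z(t)^{-n-1}}{\partial_zR(z(t),t)}+O(e^{-cn})\quad\text{for $|t|\le\delta$.}
\end{equation}

The rest of the torus has volume of order $\Lambda^d$, so there we need an integrable bound. Let $R^\flat=R-\pi_2z^2\widehat U$. This is the transform of a positive measure of mass $1-\pi_2$, so $|R^\flat|\le1-\pi_2/2$ for $|z|\le1+c$. Define $H^\flat_n\ge0$ by $\sum_nz^n\widehat{H^\flat_n}=(1-R^\flat)^{-1}$. Then $H_n^\flat$ has total mass $O(e^{-cn})$. The difference $H^\sharp_n=H_n-H^\flat_n$ satisfies
\[
\sum_{n\ge0}z^n\widehat{H^\sharp_n}=\pi_2z^2\,\widehat U\,(1-R^\flat)^{-1}(1-R)^{-1}.
\]
By~\eqref{eq:aper} and Cauchy's estimate, $|\widehat{H^\sharp_n}(t)|\ll e^{-cn}\widehat U(t)$ for $\|t\|\ge\delta$. Together with~\eqref{eq:res}, Fourier inversion gives
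\[
a_n^dH^\sharp_n(N)=\frac1{(2\pi)^d}\int_{|w|\le\delta b_n}e^{-iw\cdot N/a_n}\frac{z(w/b_n)^{-n-1}}{\partial_zR(z(w/b_n),w/b_n)}\,dw+O(b_n^de^{-cn}).
\]
The fraction in the integrand equals $\bar\ell^{-1}\exp(-\frac12w\cdot\Sigma_\rho w)+o(1)$ on compact sets. For small $\delta$, it is bounded by
\[
C\exp\Big(-c|w|^2\frac{\log(b_n/|w|)}{\log n}\Big)\ll e^{-c|w|},
\]
as one sees by considering $|w|\le n^{1/4}$ and $|w|>n^{1/4}$ separately. The result follows by dominated convergence.
\end{proof}

By Lemma~\ref{lem:key}(a), a given interval of length $k$ contains no $t_i$ with probability $O(e^{-ck})$. We use this below without further comment.

\begin{proof}[Proof of Theorem~\ref{thm:llt}]
Suppose first that $F$ and $G$ are functions of $\xi_{-m},\dots,\xi_m$ with values in $[0,1]$. They may depend on $\rho$. By stationarity, the integral in (a) equals
\[
I_n(N)=\E\big(F(\xi_0,\dots,\xi_{2m})\,G(\xi_n,\dots,\xi_{n+2m});\ \xi_m+\dots+\xi_{m+n-1}=N\big).
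\]
Let $t_+$ be the first $t_i$ exceeding $2m$, and define
\begin{align*}
\phi(t,y)&=\E\big(F(\xi_0,\dots,\xi_{2m});\ t_+=t,\ \xi_m+\dots+\xi_{t-1}=y\big),\\
\psi(k,y')&=\E_*\big(G(\xi_k,\dots,\xi_{k+2m});\ \ell_1>k,\ \xi_0+\dots+\xi_{k+m-1}=y'\big).
\end{align*}
The total mass of $\phi$ is $\int F\,d\mu$, and by~\eqref{eq:kac} that of $\psi$ is $\bar\ell\int G\,d\mu$. For fixed $m$, the variables $(t,y/\Lambda)$ and $(k,y'/\Lambda)$ are tight under these measures, uniformly in $\rho$.

Decompose according to $t_+=t$ and the last regeneration time $n-k\le n$. Up to an error whose sum over $N$ is $O(e^{-cn})$ for large $n$,
\[
I_n(N)=\sum_{t,k\le n/3}\ \sum_{y,y'\in\cL}\phi(t,y)\,H_{n-t-k}(N-y-y')\,\psi(k,y').
\]
Proposition~\ref{prop:H} and tightness now give
\begin{equation}\label{eq:In}
I_n(N)=a_n^{-d}\Big(g_\rho(N/a_n)\int F\,d\mu\int G\,d\mu+o(1)\Big)+e_n(N),
\end{equation}
where $\sum_N|e_n(N)|\ll e^{-cn}$ for large $n$, with $c$ independent of $m$. If $\eps_0$ is small and $\rho\ge e^{-\eps_0n}$, then $a_n^de^{-cn}\to0$. This proves (a) for such $F$ and $G$.

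For continuous $F$ and $G$, we may suppose by linearity that their values lie in $[0,1]$. Bound each of them above and below by its supremum and infimum over the points with given $\xi_{-m},\dots,\xi_m$. By Proposition~\ref{prop:cyl}, the $L^1$ distance between the two bounds tends to $0$ as $m\to\infty$, uniformly in $\rho$. So (a) follows.

For (b), take $F=G=1$ in~\eqref{eq:In}. For each $K$, the part of the sum with $|N|\le Ka_n$ tends to $0$ uniformly. When $K$ and $n$ are large, $a_n^{-d}g_\rho(N/a_n)$ has sum close to $1$ over this range and close to $0$ outside it. The same is then true of the probabilities $\mu(\kappa_n=N)$, and (b) follows.
\end{proof}

Let $\Delta_n=a_n^{-d}+e^{-cn}$. The proof of~\eqref{eq:In} with $F=G=1$ applies also to the restarted process, so
\begin{equation}\label{eq:sup}
\mu(\kappa_n=N)+\PP_*(\kappa_n=N)\ll\Delta_n\quad\text{for all $n\ge2$, $N\in\cL$.}
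\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lld}]
Let $x=|N|/\Lambda$. By~\eqref{eq:sup}, we may suppose that $x\ge b_n$ and that $n/x^2$ is smaller than a suitable constant. It then suffices to treat $q\ge4$, and implied constants may depend on $q$. As in~\cite{MPT}, we separate two ranges. Let $K$ be a large constant.

\medskip\noindent\textbf{The range $n\le K\log x$.} Fix a small $\eps>0$. If $\kappa_n=N$, then either two of $|X_0|,\dots,|X_{n-1}|$ exceed $x^{1-\eps}$, or the largest differs from $x$ by at most $nx^{1-\eps}$. Lemma~\ref{lem:key2} and Proposition~\ref{prop:tail} give
\[
\mu(\kappa_n=N)\ll n^2x^{-2-c}.
\]
Since $x\ge e^{n/K}$, this is $O(e^{-c'n}nx^{-2})$ for some $c'>0$.

\medskip\noindent\textbf{The range $n>K\log x$.} Here errors of size $e^{-cn}\le e^{-cn/2}x^{-2}$ are acceptable. Let $n'=\lceil n/2\rceil$ and $\mathcal E=\{\max_{j\le n'}|\kappa_j|\ge|N|/2\}$. If $\kappa_n=N$, then one half of the trajectory has displacement at least $|N|/2$. By time reversal,
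\[
\mu(\kappa_n=N)\le\mu(\mathcal E,\,\kappa_n=N)+\mu(\mathcal E,\,\kappa_n=-N).
\]
The first $t_i\ge n'$ is at most $3n/4$ with probability $1-O(e^{-cn})$. Restarting there and applying~\eqref{eq:sup}, we obtain
\begin{equation}\label{eq:half}
\mu(\kappa_n=N)\ll\Delta_n\,\mu(\mathcal E)+e^{-cn}.
\end{equation}

To estimate $\mu(\mathcal E)$, shift time by $n$. If $t_0\le n$, then the flights concerned belong to the first $2n$ blocks. Put $Z'_i=\Lambda^{-1}Z_i1_{\{\Psi_i\le x/8\}}$. Then
\[
\mu(\mathcal E)\le\PP(t_0>n)+2n\,\PP(\Psi>x/8)+\PP\Big(\max_{k\le2n}|Z'_1+\dots+Z'_k|\ge x/8\Big).
\]
By Corollary~\ref{cor:block},
\[
|\E Z'_1|\ll1/x,\qquad\E|Z'_1|^2\ll\log x,\qquad\E|Z'_1|^q\ll x^{q-2}.
\]
In particular, $2n|\E Z'_1|\le x/16$. The inequalities of Doob and Rosenthal bound the $q$'th moment of the maximum of the centred sums by a constant times $n\E|Z'_1|^q+(n\E|Z'_1|^2)^{q/2}$. Hence
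\[
\mu(\mathcal E)\ll\frac n{x^2}+\Big(\frac{n\log x}{x^2}\Big)^{q/2}.
\]
The last term is at most $(b_n/x)^q$ if $x\le n$, and is $O(n/x^2)$ if $x>n$. Substituting into~\eqref{eq:half} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polya}]
Constants may now depend on $\rho$. If $d\ge3$, then $\sum_n\mu(\kappa_n=N)<\infty$ by~\eqref{eq:sup}. By the Borel--Cantelli lemma, almost every orbit visits each scatterer finitely often.

Let $d=3$ and $\eps\in(0,1)$, and let $|N|\to\infty$. The terms with $a_n<\eps|N|$ are $O(a_n^{-1}|N|^{-2})$ for $n\ge2$, by Theorem~\ref{thm:lld} with $q=2$, and the term $n=1$ is $O(|N|^{-2})$. The terms with $a_n>|N|/\eps$ are $O(a_n^{-3})$ by~\eqref{eq:sup}. So these two ranges contribute $O(\eps/(|N|\log|N|))$.

In the remaining range, $a_{n+1}^2-a_n^2\sim2\Lambda^2\log|N|$. By Theorem~\ref{thm:llt}(a), its contribution is asymptotic to
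\[
\frac1{2\Lambda^2\log|N|}\int_{\eps^2|N|^2}^{|N|^2/\eps^2}u^{-3/2}g_\rho(N/\sqrt u)\,du.
\]
The same integral over $(0,\infty)$ equals $(2\pi)^{-1}(\det\Sigma_\rho)^{-1/2}(N\cdot\Sigma_\rho^{-1}N)^{-1/2}$. Since $\Lambda^{-2}=\rho^4$, the result follows on letting $\eps\to0$.
\end{proof}

\end{document}
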